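\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Unirationality over finite fields and function fields]{On the unirationality of complete intersections \\ over finite fields and function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth cubic hypersurface of dimension at least two over a finite field is unirational over that field, by a theorem of Koll\'ar. We prove the same for every smooth complete intersection whose dimension is large in terms of its degrees, with no condition on the size or the characteristic of the field. The result holds over all Brauer fields, perfect or not, and in particular over global function fields.
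\end{abstract}

\maketitle

\section{Introduction}

A variety over a field $k$ is called \emph{unirational} when some rational map from an affine space, with coefficients in $k$, has dense image in it. Equations of fixed degree tend to define unirational varieties once the number of variables is large. Morin~\cite{Mo} proved this for a general complex hypersurface, and the case of a general complete intersection is treated by Paranjape and Srinivas~\cite{PS}. Harris, Mazur and Pandharipande~\cite{HMP} showed that in characteristic zero \emph{every} smooth hypersurface of degree $d$ and large dimension is unirational; the parametrization is defined over any field over which the hypersurface contains a large linear space. The bounds were later improved by Beheshti and Riedl~\cite{BR} and, for general hypersurfaces, by Cheng~\cite{C2}. Erman and Riedl~\cite{ER} related the question, over the complex numbers, to the strength of the equations.

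We are interested in parametrizations over a ground field of positive characteristic $p$, above all over finite fields and global function fields. For cubics the matter was settled by Koll\'ar~\cite{Ko}: over any field, a smooth cubic hypersurface of dimension at least two with a rational point is unirational. In higher degree, a theorem about the general member of a family need not apply to a single member defined over $\bF_2$, and the proof in~\cite{HMP} rests on Bertini's theorem, which fails in characteristic $p$. For instance, the polars of the Fermat hypersurface of degree $p+1$ are geometrically $p$-fold hyperplanes. Hypersurfaces of this special shape have inseparable parametrizations, found by Shioda~\cite{Sh} and extended by Cheng~\cite{C1} to the general members of other special linear systems.

The closest earlier result valid for all smooth complete intersections in all characteristics is due to Bik, Draisma and Snowden~\cite{BDS}. Given a function $\beta\colon \bN\to\bN$, say that $k$ is a \emph{$\beta$-field} if, for every $d$, every diagonal form of degree $d$ in $\beta(d)$ variables over $k$ has a non-trivial zero. A \emph{Brauer field} is a $\beta$-field for some $\beta$. They prove that over an infinite Brauer field the rational points are Zariski dense in any variety defined by forms of sufficiently high strength. In this paper we show that these varieties are unirational, and we allow the field to be finite.

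We look for lines along which all the equations but one are constant, while the remaining one is linear. Such a line meets the variety in one point, and the lines are described by simpler equations. The main difficulty is that the simpler equations acquire large singular loci when the direction of the line is fixed. We remove these by a Frobenius substitution in the direction (Lemma~\ref{lem:regular}), and a second substitution, in the position of the line, shows that the process introduces nothing that fails to be unirational (Proposition~\ref{prop:package}).

We write $\Sing X$ for the locus where $X$ is not smooth over $k$, and we give the empty set dimension $-1$.

\begin{theorem}\label{thm:main}
Given positive integers $d_1,\ldots,d_m$ and a function $\beta$, there is an integer $N$ with the following property. Let $k$ be a $\beta$-field of any characteristic, and let $X\subset\bP^n_k$ be a complete intersection of hypersurfaces of degrees $d_1,\ldots,d_m$. If
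\[
\dim X-\dim\Sing X\ \geq\ N,
\]
then $X$ is unirational over $k$.
\end{theorem}

\begin{remark}
Finite fields, function fields of curves over finite fields, and the fields $\bF_q(\!(t)\!)$ are $\beta$-fields for $\beta(d)=d^2+1$, by the theorems of Chevalley and Lang~\cite{La}. One bound, depending only on the degrees, therefore serves for all of them. For perfect fields the hypothesis cannot be weakened: a perfect field that is not a Brauer field has smooth diagonal hypersurfaces of some fixed degree and arbitrarily large dimension without rational points. Our proof gives no explicit value of $N$, and the parametrizations that it produces may be inseparable.
\end{remark}

The theorem has a consequence in which no equations appear.

\begin{cor}\label{cor:degree}
Given $\delta$ and $\beta$, there is an integer $N$ such that every smooth, geometrically connected variety $X\subset\bP^n_k$ of degree $\delta$ and dimension at least $N$ over a $\beta$-field $k$ is unirational over $k$.
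\end{cor}

In Section~\ref{sec:geo} we study forms of high strength, their derivatives, and their behaviour under Frobenius substitutions. In Section~\ref{sec:uni} we construct the parametrizations over infinite fields. In Section~\ref{sec:fin} we pass to finite fields, and we deduce Theorem~\ref{thm:main} from a statement about strength (Theorem~\ref{thm:strength}).

\section{Geometry of forms of high strength}\label{sec:geo}

The \emph{strength} of a form $f$ of positive degree is the least $s$ such that $f=g_1h_1+\cdots+g_sh_s$, where the $g_j$ and $h_j$ are forms of positive degree; a non-zero linear form has infinite strength. The strength of a family of forms is the least strength of a non-trivial linear combination of members of equal degree. Ananyan and Hochster~\cite{AH} showed that forms of high strength behave like independent variables. We use this principle in the exact form given to it by Erman, Sam and Snowden~\cite{ESS1}.

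\subsection{Ultraproducts}\label{ss:ultra}
Fix a function $\beta$ and a non-principal ultrafilter on $\bN$. For $i\in\bN$ let $k_i$ be a $\beta$-field, and let $V_i=\bA^{n_i}_{k_i}$, where $n_i\to\infty$. The ultraproduct $K$ of the fields $k_i$ is again a $\beta$-field. Denote its characteristic by $p$; the case $p=0$ includes the possibility that the characteristic of $k_i$ tends to infinity. If $p>0$, then $[K:K^p]<\beta(p)$, since a zero of a diagonal form of degree $p$ is a linear relation over $K^p$ among its coefficients.

A \emph{space} is a sequence $U=V^r=(V_i^r)_i$, with $r\geq 0$ fixed. A \emph{form} of degree $d$ on $U$ is an element of the ultraproduct of the vector spaces $k_i[V_i^r]_d$. The forms on $U$ span a graded $K$-algebra $S(U)$, with irrelevant ideal $S(U)_+$. On a product of spaces we use the finer grading by the degree in each factor, and forms are then understood to be multihomogeneous.

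Only finitely many forms occur in any one argument. We therefore drop the index $i$, write $k$ for $k_i$, and agree that \emph{geometric assertions are made for almost all $i$}. A closed subset of a space is \emph{negligible} if, for each integer $s$, it has codimension at least $s$ for almost all $i$. The empty set is negligible.

\begin{definition}
A form of positive degree on $U$ is \emph{decomposable} if it lies in $S(U)_+^2$. A finite family of forms of positive degree is \emph{independent} if it is linearly independent over $K$ modulo $S(U)_+^2$.
\end{definition}

Thus a family is independent exactly when its strength tends to infinity along the ultrafilter.

\begin{theorem}[Erman--Sam--Snowden]\label{thm:ESS}
Any set of forms lifting a basis of $S(U)_+/S(U)_+^2$ is algebraically independent over $K$ and generates the $K$-algebra $S(U)$.
\end{theorem}

\begin{proof}
See~\cite{ESS1,ESS2}. The criterion in \cite[Theorems~2.2 and~2.11, Remark~2.12]{ESS1} applies directly. Indeed, ultraproducts of Hasse derivatives act on $S(U)$, and a form of positive degree whose first partial derivatives vanish is zero if $p=0$, and lies in $K\cdot S(U)^p$ if $p>0$, because $[K:K^p]$ is finite.
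\end{proof}

We call such a set a \emph{system of variables}.

\begin{lemma}\label{lem:extend}
Let $\Sigma$ be a finite set of forms. Any independent family can be enlarged to an independent family $H$ with $\Sigma\subset K[H]$, in such a way that the (multi)degree of each new member is at most that of some element of $\Sigma$.
\end{lemma}

\begin{proof}
Complete the family to a system of variables, and adjoin the variables that occur in the elements of $\Sigma$.
\end{proof}

The next lemma and the results of \S\ref{ss:der} are versions of results in~\cite{AH,ESS1}. We include proofs, since we need them over imperfect fields and in a relative form.

\begin{lemma}\label{lem:codim}
The common zero locus of $m$ independent forms $f_1,\ldots,f_m$ on a space $U$ has codimension $m$.
\end{lemma}

\begin{proof}
Let $d_a$ be the total degree of $f_a$. The forms $f_a(x_b)$, for $1\leq a,b\leq m$, are independent on $U^m$. Complete them to a multihomogeneous system of variables, and let $\varepsilon\colon S(U^m)\to K$ be the homomorphism sending each $f_a(x_a)$ to $1$ and all other variables to $0$. Put
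\[
g_a=f_a(\lambda_1x_1+\cdots+\lambda_mx_m)\in S(U^m)[\lambda_1,\ldots,\lambda_m].
\]
The coefficient of $\lambda^\alpha$ in $g_a$ has multidegree $\alpha$, so $\varepsilon$ kills it unless $d_b$ divides $\alpha_b$ for every $b$. The coefficient of $\lambda_b^{d_a}$ is $f_a(x_b)$. Hence $\varepsilon(g_a)-\lambda_a^{d_a}$ involves only those $\lambda_b$ with $d_b<d_a$, and the forms $\varepsilon(g_a)$ have no non-trivial common zero. It follows that the resultant of $g_1,\ldots,g_m$ is a non-zero element of $S(U^m)$. A geometric point $(x_1,\ldots,x_m)$ at which it does not vanish spans an $m$-dimensional subspace meeting the cone $f_1=\cdots=f_m=0$ only at the origin.
\end{proof}

\subsection{Derivatives}\label{ss:der}
Let $U$ and $W$ be spaces. For a form $f(x,v)$ on $U\times W$, let $\partial f(x,v,y)$ be the derivative of $f$ with respect to $v$ in the direction $y$. It is a form on $U\times W\times W$, linear in $y$. For a family $f=(f_1,\ldots,f_m)$, let $D(f)\subset U\times W$ be the locus where the Jacobian matrix with respect to $v$ has rank less than $m$. When $U$ is a point we write $df$ for $\partial f$; in this case $D(f)$ is the locus where $f\colon W\to\bA^m$ is not smooth.

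\begin{lemma}\label{lem:D}
Let $f=(f_1,\ldots,f_m)$ be a family of forms of positive degree on $U\times W$.
\begin{enumerate}
\item If $\partial f_1,\ldots,\partial f_m$ are independent, then $D(f)$ is negligible.
\item If $U$ is a point and $D(f)$ is negligible, then $f$ is independent.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $s$, the $ms$ forms $\partial f_a(x,v,y_j)$ are independent on $U\times W\times W^s$, so their zero locus has codimension $ms$ by Lemma~\ref{lem:codim}. The part of this locus lying over $D(f)$ has codimension at most $\codim D(f)+(m-1)s$. Thus $\codim D(f)\geq s$, which proves~(1). If a non-trivial linear combination of the $f_a$ equals $g_1h_1+\cdots+g_sh_s$, then $D(f)$ contains the common zero locus of the $g_j$ and $h_j$, which has codimension at most $2s$. This proves~(2).
\end{proof}

\begin{lemma}\label{lem:fibres}
Let $f=(f_1,\ldots,f_m)$ be an independent family on $W$ with $D(f)$ negligible. Then $f\colon W\to\bA^m$ is flat and surjective, and its geometric fibres are integral, normal, and not contained in $D(f)$.
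\end{lemma}

\begin{proof}
Let $a$ be a geometric point of $\bA^m$. Consider the projective scheme with equations $f_j(v)=a_jz^{\deg f_j}$. By Lemma~\ref{lem:codim} its intersection with the hyperplane $z=0$ has the expected dimension, so it is a complete intersection with no component in that hyperplane. At a singular point we have $v\in D(f)$, so the singular locus has codimension at least two. The scheme is therefore normal, by Serre's criterion, and it is connected, hence integral. Thus the fibres of $f$ are non-empty, integral, normal and of codimension $m$, and the remaining assertions follow.
\end{proof}

\begin{proposition}\label{prop:df}
If $f$ is a form of positive degree on $W$ and $df$ is decomposable, then $f$ is decomposable. Consequently a family $f$ on $W$ is independent if and only if $D(f)$ is negligible, and Lemma~\ref{lem:fibres} applies to every independent family.
\end{proposition}

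\begin{proof}
The first assertion, in degrees up to $e$, shows that the differentials of an independent family of degrees at most $e$ are independent. By Lemma~\ref{lem:D} it therefore implies the other assertions in those degrees. We prove it by induction on $e=\deg f$. If $p=0$, we use Euler's identity $ef(v)=df(v,v)$.

Suppose that $p>0$. Since $df$ is linear in $y$, a decomposition has the shape $\sum g_j(v)h_j(v,y)$. By Lemma~\ref{lem:extend}, all the partial derivatives of $f$ lie in the ideal $I$ generated by some independent family of degrees less than $e$. By induction, the ring $A=k[W]/I$ is geometrically integral and geometrically normal. Let $\mathcal{K}$ be its field of fractions. The differential of $f$ vanishes in $\Omega_{\mathcal{K}/k}$, so the image of $f$ lies in $k\mathcal{K}^p$. Choose a basis $t_1,\ldots,t_J$ of $k$ over $k^p$, and write this image as $\sum t_ju_j^p$ with $u_j\in\mathcal{K}$. The element $\sum t_j^{1/p}u_j$ is integral over the normal domain $A\otimes_kk^{1/p}$, and so belongs to it. As the $t_j^{1/p}$ form a basis of $k^{1/p}$ over $k$, every $u_j$ lies in $A$. Taking homogeneous parts, we find that $f$ is congruent modulo $I$ to a linear combination of at most $J<\beta(p)$ $p$-th powers of forms. Hence $f$ is decomposable.
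\end{proof}

\subsection{Frobenius substitutions}
Suppose that $p>0$. Let $q\geq1$ be a power of $p$, and let $t_1,\ldots,t_J$ be a basis of $K$ over $K^q$, and hence of $k$ over $k^q$. For a vector $v$, write $v^{[q]}$ for the vector of $q$-th powers of its coordinates.

\begin{definition}
The \emph{Frobenius substitution} attached to these data is the map
\[
\varphi\colon W^J\longrightarrow W,\qquad \varphi(v_1,\ldots,v_J)=t_1v_1^{[q]}+\cdots+t_Jv_J^{[q]} .
\]
We use the same letter for all affine spaces $W$. If $p=0$, the only Frobenius substitution is the identity, with $q=J=1$.
\end{definition}

A composite of two Frobenius substitutions is again one. If $f$ is a form on $W$, then $f\circ\varphi$ is a polynomial in the $q$-th powers of the coordinates. Expanding its coefficients in our basis, we get
\[
f\circ\varphi=t_1(f^{(1)})^q+\cdots+t_J(f^{(J)})^q
\]
for unique forms $f^{(j)}$ on $W^J$ of the same degree as $f$; on a product of spaces the multidegree is also preserved. For a family $f$ of $m$ forms, let $f^\sharp$ be the family of all $mJ$ forms $f_a^{(j)}$. As maps $W^J\to\bA^m$, we have
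\[
f\circ\varphi=\varphi\circ f^\sharp .
\]

\begin{lemma}\label{lem:sharp}
Let $f$ be an independent family of $m$ forms on $W$. Then $f^\sharp$ is independent. If $v\notin D(f)$ and $a'\in\bA^{mJ}$ are points over an algebraically closed field with $\varphi(a')=f(v)$, then there is a point $v'\in W^J$ with $\varphi(v')=v$ and $f^\sharp(v')=a'$.
\end{lemma}

\begin{proof}
We may assume that $p>0$. Let $\tilde f$ be the family over $k^{1/q}$ obtained by taking $q$-th roots of the coefficients of $f$. Then $f^\sharp$ is the Weil restriction of $\tilde f$ to $k$, written in the basis $t_j^{1/q}$. For an algebraically closed field $\Omega\supset k$, the algebra $B=k^{1/q}\otimes_k\Omega$ is a local Artinian ring with residue field $\Omega$. A point $v'\in W^J(\Omega)$ is a point of $W(B)$, and $\varphi(v')$ is the coordinatewise $q$-th power of its residue.

The differential of $f^\sharp$ at $v'$ is the $B$-linear differential of $\tilde f$. By Nakayama's lemma it is surjective exactly when the differential of $f$ at $\varphi(v')$ is surjective. Hence $D(f^\sharp)=\varphi^{-1}(D(f))$. This set is negligible, since $\varphi$ is a surjective homomorphism of algebraic groups, and so $f^\sharp$ is independent by Proposition~\ref{prop:df}. The second assertion says that a smooth solution of $\tilde f=a'$ over $\Omega$ lifts to $B$, which is Hensel's lemma.
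\end{proof}

\subsection{Forms in two sets of variables}
An independent family $R(x,v)$ need not stay independent when $x$ is fixed, even if $x$ is general. The following variant of the regularization procedure of Schmidt~\cite{Sc} and Ananyan and Hochster~\cite{AH} deals with this.

\begin{lemma}\label{lem:regular}
Let $R_1,\ldots,R_m$ be forms on $V\times V$ whose degrees in $v$ lie between $1$ and $e$. There are a Frobenius substitution $\varphi\colon U=V^J\to V$, a finite set $g$ of forms of positive degree on $U$, and forms $P_1,\ldots,P_l$ on $U\times V$ whose degrees in $v$ lie between $1$ and $e$, such that $\partial P_1,\ldots,\partial P_l$ are independent and
\begin{equation}\label{eq:reg}
R_a(\varphi(x),v)\in K[P_1,\ldots,P_l]+g\cdot S(U\times V)\qquad (1\leq a\leq m).
\end{equation}
\end{lemma}

\begin{proof}
Begin with $\varphi$ the identity, $g$ empty, and $P=R$. Suppose that we have data satisfying~\eqref{eq:reg} for which the $\partial P_b$ are not independent. After an invertible linear change among those $P_b$ that have a given bidegree, we may assume that $\partial P_1$ is decomposable.

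If $p=0$, Euler's identity in $v$ shows that $P_1$ is decomposable. If $p>0$, make a further Frobenius substitution with $q=p$ in the variable $x$, in all the data. This preserves~\eqref{eq:reg} and the degrees in $v$. The partial derivatives of $P_1$ with respect to $x$ now vanish, so the differential of $P_1$ with respect to all its variables is the decomposable form $\partial P_1$. By Proposition~\ref{prop:df}, $P_1$ is again decomposable.

Write $P_1=\sum A_jB_j$, with bihomogeneous factors of positive degree. If one factor of a term depends only on $x$, add that factor to $g$. Otherwise the degrees in $v$ of both factors are positive and smaller than that of $P_1$, and we add both factors to $P$. Now delete $P_1$. Condition~\eqref{eq:reg} still holds, and in the list of the degrees in $v$ of the $P_b$ one entry has been replaced by finitely many smaller ones. This can happen only finitely many times.
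\end{proof}

\begin{example}
Let the fields be perfect of characteristic $p$, and let $F=\sum v_j^{p+1}$. The mixed terms in $F(v+x)$ are $R_1=\sum x_jv_j^p$ and $R_2=\sum x_j^pv_j$. They are independent, but $\partial R_1=0$. With $\varphi(x)=x^{[p]}$ they become $P_1^p$ and $P_2$, where $P_1=\sum x_jv_j$ and $P_2=\sum x_j^{p^2}v_j$. For fixed $x\neq0$ these two linear forms in $v$ are linearly independent, unless the point $[x]$ is defined over $\bF_{p^2}$.
\end{example}

In general the lemma expresses $R$ as $\Gamma(P)$ for a polynomial map $\Gamma$ about which we know very little. Parts~(2) and~(3) of the next proposition parametrize enough of the fibres of $\Gamma$ for our purposes. We use Brauer's theorem~\cite{Br}: over a Brauer field, any system of forms of given degrees in sufficiently many variables vanishes on a linear subspace of any prescribed dimension. Applied to $K$, this gives a bound that is valid for almost all the fields $k_i$.

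\begin{proposition}\label{prop:package}
Assume that the fields $k_i$ are infinite. Let $R=(R_1,\ldots,R_m)$ be an independent family on $V\times V$ whose degrees in $v$ lie between $1$ and $e$, and let $E$ be a finite set of forms of positive degree on $V$. There exist a Frobenius substitution $\varphi\colon U=V^J\to V$, a linear subspace $\Lambda\subset U$ over $k$ of dimension $mJ+1$, forms $P=(P_1,\ldots,P_l)$ on $U\times V$, an independent family $H=(H_1,\ldots,H_M)$ on $V$ of degrees at most $e$, and polynomial maps over $k$
\[
\Gamma\colon\bA^l\to\bA^m,\qquad \Delta\colon\bA^{mJ}\times\bA^{m'}\to\bA^l,\qquad \Theta\colon\Lambda\times\bA^M\to\bA^l,
\]
with the following properties. We write $\Lambda^\circ=\Lambda\smallsetminus\{0\}$.
\begin{enumerate}
\item On $\Lambda\times V$ we have $E(\varphi(x))=0$, $R(\varphi(x),v)=\Gamma(P(x,v))$ and $P(x,v)=\Theta(x,H(v))$.
\item The identity $\Gamma(\Delta(r,r'))=\varphi(r)$ holds.
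\item For geometric points $x\in\Lambda$ and $v'\in U$, the point $P(x,\varphi(v'))$ is of the form $\Delta(R^\sharp(x,v'),r')$ for some $r'$.
\item The map $\Lambda^\circ\times\bA^M\to\Lambda^\circ\times\bA^l$ given by $(x,h)\mapsto(x,\Theta(x,h))$ is a Zariski locally trivial fibration with fibre $\bA^{M-l}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\varphi$, $g$ and $P$ from Lemma~\ref{lem:regular}, and choose $\Gamma$ so that
\begin{equation}\label{eq:Gamma}
R(\varphi(x),v)\equiv\Gamma(P(x,v))\pmod{g}.
\end{equation}

We first construct $\Delta$. By Lemma~\ref{lem:sharp}, applied to the space $V\times V$, the family $R^\sharp(x,v')$ is independent on $U\times U$; its members have positive degree in $v'$. Enlarge it to an independent family $(R^\sharp,R',g')$ whose algebra contains $g$ and the forms $P_b(x,\varphi(v'))$. Here $R'$ consists of the $m'$ new members of positive degree in $v'$, and $g'$ of those that depend only on $x$. The forms in $g$ lie in the ideal generated by $g'$, and there is a polynomial map $\Delta$ with
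\begin{equation}\label{eq:Delta}
P(x,\varphi(v'))\equiv\Delta(R^\sharp,R')\pmod{g'}.
\end{equation}
Putting $v=\varphi(v')$ in~\eqref{eq:Gamma}, we obtain $\varphi(R^\sharp)\equiv\Gamma(\Delta(R^\sharp,R'))$ modulo $g'$. By Theorem~\ref{thm:ESS}, the members of $(R^\sharp,R')$ are algebraically independent modulo $g'$. This proves~(2).

Next we choose $\Lambda$. The set $D=D(P)\subset U\times V$ is negligible by Lemma~\ref{lem:D}, and it is stable under rescaling $x$. Let $s=s_i$ be the integer part of $\frac12\min(\codim D,n_i)$, so that $s_i\to\infty$ along the ultrafilter. Let $B\subset U$ be the closure of the set of points $x$ for which the fibre $D_x$ has codimension less than $s$ in $V$. Then $B$ is a cone of codimension at least $s$, or is empty. By Brauer's theorem there is an integer $\nu$, independent of $i$, such that every $\nu$-dimensional subspace of $U$ contains a subspace of dimension $mJ+1$ on which $g'$ and $E\circ\varphi$ vanish. Since $k$ is infinite and $s\geq\nu$, some $\nu$-dimensional subspace over $k$ meets $B$ at most in the origin. We choose $\Lambda$ inside it. Now~\eqref{eq:Gamma} gives the second identity in~(1), and~\eqref{eq:Delta} gives~(3).

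Finally, write the restriction of $P$ to $\Lambda\times V$ as a polynomial in the coordinates of $\Lambda$. Its coefficients are finitely many forms on $V$ of degree at most $e$. By Lemma~\ref{lem:extend} they are polynomials in an independent family $H$ of degrees at most $e$. This defines $\Theta$ and completes the proof of~(1). If the coordinate $h_j$ is given the weight $\deg H_j$, then each component of $\Theta(x,h)$ is weighted homogeneous in $h$, of positive weight.

Let $x\in\Lambda^\circ$ be a geometric point. If the linear part of $\Theta(x,\cdot)$ had rank less than $l$, the chain rule would show that $D_x$ contains the locus $H=0$, of codimension $M$. This is impossible, since $x\notin B$ and $s>M$. Locally on $\Lambda^\circ$ we can therefore adjoin $M-l$ of the coordinates $h_j$ to the components of $\Theta$ so as to obtain a weighted homogeneous polynomial map with invertible linear part. Such a map is an isomorphism, as one sees by solving for the $h_j$ in order of increasing weight. This proves~(4).
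\end{proof}

\section{Unirationality}\label{sec:uni}

In this section the fields $k_i$ are infinite. We show that the fibres of an independent family are unirational. The induction passes through generic fibres, so we have to allow certain extensions of $k$. We call a closed subset of a variety unirational if it is the closure of the image of a rational map from an affine space; such a set is geometrically irreducible.

\begin{definition}
If $p>0$, a field extension $L$ of $k$ is \emph{admissible} if $L=kL^p$. If $p=0$, every extension is admissible.
\end{definition}

The field $k$ itself is admissible. If $L$ is admissible and $p>0$, then $L=kL^q=\sum t_jL^q$. Hence every Frobenius substitution is surjective on $L$-points.

In the next lemma a purely inseparable extension of the parameters is absorbed by the Frobenius map. This is a standard device; it is used, for example, in~\cite{Sh} and in the proof of~\cite[Theorem~3.2]{STV}.

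\begin{lemma}\label{lem:total}
Let $f\colon V\to\bA^m$ be given by an independent family. Let $L$ be admissible, let $C$ be a variety over $L$, let $Z\subset C\times\bA^m_L$ be a unirational closed subset, and put
\[
\widetilde Z=\{(c,v)\in C\times V_L : (c,f(v))\in Z\}.
\]
Then $\widetilde Z$ is irreducible and maps onto $Z$. If $f^{-1}(a)$ is unirational over $L'$ for every admissible $L'$ and every $a\in\bA^m(L')$, then $\widetilde Z$ is unirational over $L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fibres} and Proposition~\ref{prop:df}, the map $\widetilde Z\to Z$ is flat and surjective with irreducible fibres. This gives the first assertion, and shows that the generic fibre is dense in $\widetilde Z$. Let $y\mapsto(c(y),a(y))$ be a dominant rational map from an affine space to $Z$. If $p=0$, let $L'=L(y)$. If $p>0$, let $L'$ be the union of the fields $L(y^{1/q})$, where $q$ runs over the powers of $p$. The field $L'$ is admissible, so $f^{-1}(a(y))$ has a dominant parametrization $\xi\mapsto\psi(\xi)$ over $L'$. The coefficients of $\psi$ lie in $L(z)$, where $z^{[q]}=y$ for some $q$ (and $q=1$ if $p=0$). The map $(z,\xi)\mapsto(c(z^{[q]}),\psi(\xi))$ is a rational map over $L$ that dominates $\widetilde Z$.
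\end{proof}

The lines in the following proof meet one of the hypersurfaces to high order at infinity. Parametrizations by highly tangent lines are classical for cubics and quartics, and were developed for general complete intersections in~\cite{C2}.

\begin{theorem}\label{thm:fibres}
Let $Q$ be an independent family of forms on $V$. For almost all $i$, and for every admissible extension $L$ of $k_i$, the fibre of $Q$ over every $L$-point is unirational over $L$.
\end{theorem}

\begin{proof}
Let $d$ be the largest degree in $Q$, and write $Q=(F_1,\ldots,F_c,G)$, where the $F_j$ have degree $d$ and the members of $G$ have smaller degree. We argue by induction on the pair $(d,c)$, ordered lexicographically. If $Q$ is empty or $d=1$, the fibres are affine spaces. Suppose then that $d\geq2$.

We first write down equations for the lines. For each member $f$ of $Q$, expand
\[
f(v+\lambda x)=f(v)+\sum_{j\geq1}\lambda^jf_{[j]}(x,v).
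\]
Put $\ell=(F_1)_{[1]}$, and let $\Sigma$ be the set of all the other forms $f_{[j]}$. The form $(F_j)_{[1]}$ is the differential of $F_j$, so by Proposition~\ref{prop:df} the family
\[
G(v),\ \ell,\ (F_2)_{[1]},\ \ldots,\ (F_c)_{[1]}
\]
is independent on $V\times V$. Enlarge it, by Lemma~\ref{lem:extend}, until its algebra contains $\Sigma$. Let $T$ consist of the members of the enlarged family, other than $\ell$, that have positive degree in both $x$ and $v$, and let $E$ consist of those that depend only on $x$.

The form $\ell$ has total degree $d$, so it could occur in the expression for an element of $\Sigma$ only if that element had bidegree $(1,d-1)$. These elements are $(F_2)_{[1]},\ldots,(F_c)_{[1]}$, which are themselves members of the family. Thus $\ell$ does not occur. Since every element of $\Sigma$ has positive degree in $x$, it follows that $\Sigma$ lies in the ideal generated by $T$ and $E$. Consequently, whenever $T(w,v)=0$ and $E(w)=0$, we have
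\begin{equation}\label{eq:line}
\begin{aligned}
F_1(v+\lambda w)&=F_1(v)+\lambda\,\ell(w,v),\\
f(v+\lambda w)&=f(v)\quad\text{for the other members $f$ of $Q$.}
\end{aligned}
\end{equation}

The family $R=(G,T,\ell)$ is independent, and its degrees in $v$ lie between $1$ and $d-1$. Let $m$ be the number of its members. Apply Proposition~\ref{prop:package} to $R$ and $E$, with $e=d-1$, and write $\Gamma=(\Gamma_G,\Gamma_T,\Gamma_\ell)$. The members of $H$ have degree less than $d$, so $(H,F_1,\ldots,F_c)$ is independent, and the inductive hypothesis applies to $(H,F_2,\ldots,F_c)$. All the choices so far are independent of $L$ and of the fibre.

Now let $L$ be admissible, and let $X\subset V_L$ be the fibre
\[
F_1=a_1,\ \ldots,\ F_c=a_c,\qquad G=b,
\]
where the $a_j$ and $b$ are defined over $L$. Choose $b'$ over $L$ with $\varphi(b')=b$. The coordinates of the factor $\bA^{mJ}$ in the source of $\Delta$ correspond to the members of $R^\sharp=(G^\sharp,T^\sharp,\ell^\sharp)$. Let $A\subset\bA^{mJ}_L\times\bA^{m'}_L$ be the affine subspace on which the coordinates corresponding to $G^\sharp$ equal $b'$ and those corresponding to $T^\sharp$ vanish. Let $Y\subset\bA^l_L$ be the closure of $\Delta(A)$. It is unirational, and Proposition~\ref{prop:package}(2) shows that
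\begin{equation}\label{eq:Y}
\Gamma_G|_Y=b,\qquad \Gamma_T|_Y=0,\qquad \Gamma_\ell|_Y\not\equiv0 .
\end{equation}
By Proposition~\ref{prop:package}(4), the set
\[
Z=\{(x,h)\in\Lambda^\circ_L\times\bA^M_L:\Theta(x,h)\in Y\}
\]
is a Zariski locally trivial fibration in affine spaces over $\Lambda^\circ_L\times Y$, so it is unirational too. Put
\begin{align*}
W&=\{(x,v)\in\Lambda^\circ_L\times V_L : P(x,v)\in Y,\ F_2(v)=a_2,\ \ldots,\ F_c(v)=a_c\},\\
W'&=\{(x,v)\in W:F_1(v)=a_1\}.
\end{align*}
The condition $P(x,v)\in Y$ says that $(x,H(v))\in Z$. Lemma~\ref{lem:total}, applied to $(H,F_2,\ldots,F_c)$, shows that $W$ is unirational. Applied to $(H,F_1,\ldots,F_c)$, it shows that $W'$ is irreducible and that $P$ maps $W'$ onto $Y$.

Let $(x,v)\in W$ and $w=\varphi(x)$. By Proposition~\ref{prop:package}(1) and~\eqref{eq:Y}, we have $G(v)=b$, $T(w,v)=0$ and $E(w)=0$. Moreover the function $\ell(w,v)=\Gamma_\ell(P(x,v))$ does not vanish identically on $W'$. In view of~\eqref{eq:line}, the formula
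\[
\rho(x,v)=v+\frac{a_1-F_1(v)}{\ell(w,v)}\,w
\]
defines a rational map $\rho\colon W\dashrightarrow X$ over $L$. It is defined on a dense open subset of $W'$, where it agrees with the projection $(x,v)\mapsto v$. It remains to show that this projection $W'\to X$ is dominant.

Let $u$ be a geometric point of $X$ outside $D(Q)$; such points are dense, by Lemma~\ref{lem:fibres}. Then $u\notin D(G)$, and Lemma~\ref{lem:sharp} provides $u'\in U$ with $\varphi(u')=u$ and $G^\sharp(u')=b'$. The equations $T^\sharp(x,u')=0$ are homogeneous of positive degree in $x$, and there are fewer than $\dim\Lambda=mJ+1$ of them. They therefore have a geometric solution $x\in\Lambda^\circ$. By Proposition~\ref{prop:package}(3), the point $P(x,u)$ lies in $\Delta(A)\subset Y$. Hence $(x,u)\in W'$. Thus $\rho$ is dominant and $X$ is unirational.
\end{proof}

\section{Unirationality over finite fields and function fields}\label{sec:fin}

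We now allow the $k_i$ to be arbitrary $\beta$-fields. A finite field $k$ is handled by passing to the imperfect field $k(t)$.

\begin{proposition}\label{prop:all}
Let $f=(f_1,\ldots,f_m)$ be an independent family on $V$. For almost all $i$, and for every unirational closed subset $Y\subset\bA^m_k$, the set $f^{-1}(Y)$ is unirational over $k$.
\end{proposition}

\begin{proof}
If almost all the $k_i$ are infinite, combine Theorem~\ref{thm:fibres} and Lemma~\ref{lem:total}. Otherwise almost all of them are finite, and the fields $k_i(t)$ are infinite $\beta'$-fields for $\beta'(d)=d^2+1$. The family $f$ remains independent over these fields, by the geometric criterion in Proposition~\ref{prop:df}. Hence $f^{-1}(Y)$ is dominated over $k(t)$ by some $\bA^s$. Regarding $t$ as one more parameter, we obtain a dominant rational map $\bA^{s+1}\dashrightarrow f^{-1}(Y)$ over $k$.
\end{proof}

We can now leave the ultraproduct. The two parts of the next theorem strengthen the two main theorems of~\cite{BDS}, in which the conclusions concern the Zariski closure of the set of rational points.

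\begin{theorem}\label{thm:strength}
Given positive integers $d_1,\ldots,d_m$ and a function $\beta$, there is an integer $N$ with the following properties. Let $f=(f_1,\ldots,f_m)$ be forms of degrees $d_1,\ldots,d_m$ in $n$ variables over a $\beta$-field $k$.
\begin{enumerate}
\item If $f$ has strength at least $N$, then the fibres of $f\colon\bA^n\to\bA^m$ are geometrically integral, and the preimage of every unirational closed subset of $\bA^m_k$ is unirational over $k$.
\item Whatever the strength of $f$, the set $f^{-1}(0)$ contains a subvariety of codimension at most $N$ in $\bA^n$ that is unirational over $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that~(1) fails for every $N$, and choose a counterexample over a field $k_i$ for $N=i$. Adding unused variables changes neither the strength nor the truth of the conclusion, so we may assume that $n_i\to\infty$. We are then in the setting of \S\ref{ss:ultra}, and the counterexamples define an independent family. This contradicts Proposition~\ref{prop:df} or Proposition~\ref{prop:all}.

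If~(2) fails for every $N$, choose counterexamples in the same way. Here $n_i>i$, since the origin is unirational. By Lemma~\ref{lem:extend}, the resulting forms are polynomials without constant term in an independent family $H_1,\ldots,H_M$. The locus $H=0$ has codimension $M$ by Lemma~\ref{lem:codim}, and is unirational by Proposition~\ref{prop:all}. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_1,\ldots,f_m$ be equations for $X$. Suppose that a non-trivial linear combination of equations of equal degree is $g_1h_1+\cdots+g_sh_s$, with factors of positive degree. The Jacobian matrix of $f$ drops rank where all the $g_j$ and $h_j$ vanish, so $\dim\Sing X\geq\dim X-2s$. The hypothesis therefore implies that $f$ has strength at least $N/2$. If $N$ is twice the bound in Theorem~\ref{thm:strength}, then the affine cone $f^{-1}(0)$ is geometrically integral and unirational over $k$, and so is $X$.
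\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Replacing $\bP^n$ by the linear span of $X$, we may assume that $X$ has codimension less than $\delta$. Erman, Sam and Snowden~\cite{ESS3} prove that a smooth projective variety of given degree and codimension is a complete intersection once its dimension exceeds a bound that does not depend on the field. Thus, for $N$ large, $X$ is a complete intersection over an algebraic closure of $k$. It is then one over $k$, because the degrees of the minimal generators of its ideal are unchanged by field extension. The product of these degrees is $\delta$, so only finitely many multidegrees occur, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
The field $\bF_q(t_1,\ldots,t_s)$ is a $\beta$-field for $\beta(d)=d^{s+1}+1$, by~\cite{La}. Consider a variety over $\bF_q$ fibred over $\bP^s$, whose generic fibre is a smooth complete intersection of degrees $d_1,\ldots,d_m$. By Theorem~\ref{thm:main}, it has a unirational parametrization over $\bF_q$ commuting with the projection to $\bP^s$, as soon as the fibre dimension is large in terms of $s$ and the $d_j$. No base change is needed, and the bound does not depend on $q$ or on the degenerate fibres.
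\end{remark}

\end{document}
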